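\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\CC}{\operatorname{CC}}
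\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Twisted $\chi_y$-genera and Bohr--Sommerfeld counts]{Twisted $\chi_y$-genera equal Bohr--Sommerfeld counts\\ for hyper-K\"ahler SYZ fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a polarized compact hyper-K\"ahler manifold with the special Lagrangian fibration obtained by twisting a holomorphic Lagrangian fibration over $\PP^n$. We prove that, for every $p$, the Euler characteristic of the $p$-forms with values in the polarization is a finite sum over the fibers. A fiber contributes the $p$-th perverse piece of its cohomology with coefficients in the holonomy of the polarization. Nothing is assumed about the singular fibers. The main step identifies the SYZ transform of the $p$-forms, near every unitary flat line bundle, with the associated graded of a Hodge module.
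\end{abstract}

\maketitle

\section{Introduction}

The proposal of Strominger, Yau and Zaslow \cite{SYZ} asks one to recover the complex geometry of a Calabi--Yau manifold from a fibration by special Lagrangian tori. The difficulty lies in the singular fibers. Lau, Leung and Wu \cite{LLW} computed their effect for toric Calabi--Yau surfaces, and checked on periods that the outcome agrees with the hyper-K\"ahler twist.

The twist is available in every dimension. It turns a holomorphic Lagrangian fibration of a compact hyper-K\"ahler manifold into a special Lagrangian fibration for a Ricci-flat metric. The fibers may be reducible and non-reduced, and their singularities have not been classified. Does the SYZ dictionary survive such fibers?

One entry of the dictionary concerns a polarization $L$. Its sections should correspond to the Bohr--Sommerfeld fibers, those on which $L$ has trivial holonomy. The two numbers agree for fibrations without singular fibers \cite{And}. The case of K3 surfaces with nodal fibers was treated by Tyurin \cite{Tyu} and Hattori \cite{Hat}; see also \cite{FFY}. This entry involves only the structure sheaf. Hodge theory involves all the bundles $\Omega^p$, and their T-duals acquire new components over the singular fibers. In the absence of $L$, Shen and Yin \cite{SY} showed that the Hodge numbers of the total space equal the numbers defined by the perverse filtration on its cohomology. We prove an identity of this kind with coefficients in $L$, in which the perverse side is concentrated on finitely many fibers.

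\begin{theorem}[see Theorem \ref{main} and Section \ref{twist}]\label{intro}
Let $M$ be a compact irreducible hyper-K\"ahler manifold with a holomorphic Lagrangian fibration $\pi:M\to\PP^n$, and suppose that the real part of the symplectic form has an integral class. Let $(M_J,L)$ be the polarized manifold obtained by the twist. Then $H^*(F_b,L)=0$ for all but finitely many fibers $F_b$, and for every $p$
$$\chi(M_J,\Omega^p\otimes L)=\sum_{b\in\PP^n}\ \sum_q(-1)^q\dim\gr^P_pH^{p+q}(F_b,L).$$
\end{theorem}

On the right, $L$ is the unitary local system that the polarization induces on the fiber, and $P$ is the perverse filtration. For $p>0$ the sum includes singular fibers which are not Bohr--Sommerfeld. For manifolds of $K3^{[n]}$ type the total is a coefficient of an explicit infinite product (Corollary \ref{product}). For linear systems on K3 surfaces it is therefore independent of the divisibility of the curve class.

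The proof has two parts. The first computes the SYZ transform of $\Omega^p$. Near any unitary flat line bundle $N$, the transform is the associated graded of a Hodge module occurring in $R\pi_*N$ (Theorem \ref{transform}). For trivial $N$, on the formal neighborhood of the zero section of a relative Picard space, such an isomorphism was conjectured by Maulik, Shen and Yin \cite{MSY}. They proved it for smooth fibrations and for some elliptic surfaces, and the case $p=0$ is closely related to \cite{Mat05,Ari}. Schnell \cite{Sch} proved a version in which the transform is replaced by the BGG correspondence. From his work we take the idea of playing the Lefschetz operators of the K\"ahler form and of the symplectic form against each other. Our last step, conjugation by the exponential of the K\"ahler form, is in the spirit of Carrell and Lieberman \cite{CL}.

The second part concerns the transform of $L$, which is a real and possibly discontinuous section of the dual fibration. We show that near any fiber, however singular, it behaves like the differential of a function at a minimum. Kashiwara's index theorem then evaluates the local intersection numbers.

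Section \ref{review} fixes notation and defines the local invariants. Section \ref{SYZ} computes the SYZ transform. Section \ref{mainsec} proves the main theorem and gives its consequences.

\begin{remark}
The theorem is about Euler characteristics, and it fails for individual values of $q$. On a K3 surface with $24$ nodal fibers, those fibers contribute to $p=q=1$, while $H^1(\Omega^1\otimes L)=0$ for sufficiently ample $L$. We say nothing about Calabi--Yau manifolds which are not hyper-K\"ahler.
\end{remark}

\section{Lagrangian fibrations of hyper-K\"ahler manifolds}\label{review}

\subsection{Standard facts}\label{facts}
Let $M$ be a compact irreducible holomorphic symplectic K\"ahler manifold of dimension $2n$, with symplectic form $\Omega$. Let $\pi:M\to B=\PP^n$ be a Lagrangian fibration. We write $F_b=\pi^{-1}(b)$ and $M_U=\pi^{-1}(U)$.

By \cite{Mat00}, all fibers have pure dimension $n$, so $\pi$ is flat, and $\Omega$ vanishes on every subvariety of a fiber. By strictness of the weight filtration \cite{Del74,Fuj}, the class $[\Omega]$ restricts to zero on $F_b$. Call a coordinate ball $U$ centered at $b$ \emph{small} if $M_U$ retracts onto $F_b$. For such $U$ the form $\Omega$ is exact on $M_U$.

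Rational classes are dense in $H^2(M,\R)$. We can thus fix a K\"ahler form $\kappa$ whose class lies in $H^2(M,\Z)+\Re(\C[\Omega])$. Over a small ball $\kappa$ is the curvature form of a positive line bundle, so $\pi$ is locally projective.

A local holomorphic $1$-form $\xi$ on $B$ defines a vertical holomorphic vector field $v_\xi$ by $\iota_{v_\xi}\Omega=\pi^*\xi$. Put
$$c(\xi)=\iota_{v_\xi}\kappa .$$
This is a $\dbar$-closed $(0,1)$-form. Matsushita's theorem \cite{Mat05,Sch} says that
\begin{equation}\label{matsushita}
\Omega^1_B\longrightarrow R^1\pi_*\cO_M,\qquad \xi\longmapsto[c(\xi)],
\end{equation}
is an isomorphism. A class $u\in H^1(F_b,\R)$ is represented by a closed real $1$-form near $F_b$. We let $\xi(u)\in T_b^*B$ be the value at $b$ of the $1$-form that corresponds to $-2\pi i\,u^{0,1}$ under \eqref{matsushita}.

Fix an algebraic Whitney stratification $\cW$ of $B$ with the following properties for each stratum $W$.
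\begin{enumerate}
\item The map $\pi$ is a topological fiber bundle over $W$.
\item There is a smooth proper K\"ahler family $Y\to W$ with a map $Y\to M$ over $B$, such that every connected component of $Y_b$ is a resolution of a component of $F_b$.
\end{enumerate}
Property (2) is obtained by resolution, generic smoothness and Noetherian induction. By (1), $R\pi_*N$ is $\cW$-constructible for every local system $N$ on $M_U$. Its singular support therefore lies in the closed conic set $T^*_\cW B=\bigcup_WT^*_WB$.

We also fix a finite partition of the strata into contractible subanalytic \emph{cells} over which $\pi$ is subanalytically trivial. Over each cell we choose subanalytic families of loops forming a basis of $H_1(F_b,\Q)$. For $u\in H^1(F_b,\C)$, let $\|u\|$ be the largest absolute value of its periods on these loops. Below, \emph{definable} means definable in the o-minimal structure $\R_{\rm an,exp}$; see \cite{vdDM}.

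\subsection{Action variables}\label{action}
Assume from now on that $[\Re\Omega]$ is integral. Let $L$ be the Hermitian line bundle with a unitary connection $\nabla$ of curvature $-2\pi i\Re\Omega$. It is unique up to isomorphism because $M$ is simply connected.

Fix $b_0\in B$ and a small ball $U$ with coordinates centered at $b_0$. Choose a smooth $1$-form $\lambda$ on $M_U$ with $d\lambda=\Omega$ and with zero periods on $F_{b_0}$. The connection $\nabla+2\pi i\Re\lambda$ is flat, and has the same holonomy as $\nabla$ on $F_{b_0}$. We call its local system $L_{b_0}$. The \emph{action variable} based at $b_0$ is
$$Z(b)=[\lambda|_{F_b}]\in H^1(F_b,\C),\qquad b\in U.$$
If $N$ is a flat connection and $u$ a closed real $1$-form, write $N(u)$ for $N-2\pi iu$. Near $F_b$ we then have
\begin{equation}\label{shift}
L_b=L_{b_0}(u)\quad\text{with}\quad [u]=\Re Z(b).
\end{equation}

\begin{lemma}\label{holder}
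Near $b_0$, the periods of $Z$ are definable on each cell, and $\|Z(b)\|\le C|b|^\delta$ for some $C,\delta>0$.
\end{lemma}

\begin{proof}
Take a subanalytic deformation retraction of a neighborhood of $F_{b_0}$ onto $F_{b_0}$. Let $\gamma\subset F_b$ be one of the chosen loops and $\gamma_0\subset F_{b_0}$ its retraction. Then $\int_\gamma\lambda$ is the integral of $\Omega$ over a subanalytic cylinder from $\gamma_0$ to $\gamma$, so it is definable by \cite{CLR}.

The loops $\gamma$ and $\gamma_0$ vary in subanalytic families, so their lengths are bounded. By the \L ojasiewicz inequality the retraction moves points of $F_b$ by $O(|b|^\delta)$. Hence the geodesic homotopy from $\gamma_0$ to $\gamma$ has area $O(|b|^\delta)$, and Stokes' theorem gives the bound.
\end{proof}

\subsection{The local invariants}
For a unitary local system $N$ of rank one on $M_U$, put
$$\sP_i(N)={}^p\mathcal H^i\big(R\pi_*N[2n]\big).$$
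We use Saito's direct image theorem \cite[Th\'eor\`eme 5.3.1]{Sai} for unitary coefficients; see \cite{PPS} for complex Hodge modules. It says that each $\sP_i(N)$ underlies a polarizable Hodge module, that the filtered direct image is strict, and that $\kappa^i:\sP_{-i}(N)\to\sP_i(N)$ is an isomorphism of Hodge modules up to a Tate twist. In particular $R\pi_*N[2n]\cong\bigoplus_i\sP_i(N)[-i]$.

The perverse filtration $P$ on $H^*(F_b,L)=(R\pi_*L_b)_b$ is induced by the perverse truncations of $R\pi_*L_b[n]$.

\begin{definition}
The Bohr--Sommerfeld numbers of the fiber $F_b$ are
$$h^{p,q}_b=\dim\gr^P_pH^{p+q}(F_b,L)=\dim\mathcal H^{q-n}\big(\sP_{p-n}(L_b)\big)_b .$$
\end{definition}

For a smooth fiber all these numbers vanish unless $L$ has trivial holonomy, in which case the nonzero ones are $h_b^{p,0}=\binom{2n}{p}$.

\section{The SYZ transform of holomorphic forms}\label{SYZ}

Let $N$ be a unitary local system of rank one on $M_U$. Let $t_1,\dots,t_n$ be coordinates on $U$, and write covectors as $\xi=\sum\xi_jdt_j$. The operator $\dbar_N+c(\xi)$ defines a holomorphic line bundle $\cP_N$ on $T^*U\times_UM=\C^n\times M_U$. On a smooth fiber, $\xi$ parametrizes the universal cover of the dual torus. We define the SYZ transform of $\Omega^p_M$ by
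$$\cE^p(N)=R\pr_*\big(\Omega^p_M\otimes\cP_N\big),\qquad \pr:T^*U\times_UM\to T^*U.$$
It is a perfect complex of Tor-amplitude $[0,n]$.

\begin{theorem}\label{transform}
On a neighborhood of the zero section of $T^*U$, the complex $\cE^p(N)$ is concentrated in degree $n$. Its cohomology sheaf is isomorphic to the associated graded, for the Hodge filtration, of the right $\mathcal D$-module of $\sP_{n-p}(N)$. In particular its support cycle is the characteristic cycle $\CC(\sP_{p-n}(N))$.
\end{theorem}

The proof does not use that \eqref{matsushita} is an isomorphism. That fact follows from the case of trivial $N$ and $p=0$, where the theorem identifies $\cE^0(N)$ with a Koszul complex.

\subsection{Proof of Theorem \ref{transform}}
Fix $b_0\in U$ and let $R=\cO_{B,b_0}$. Let $A^{p,q}$ be the $R$-module of germs along $F_{b_0}$ of smooth $(p,q)$-forms with values in $N$. We give it \emph{degree} $m=p+q-2n$ and \emph{weight} $k=p-n$. The complex $(A,\dbar)$ has finitely generated cohomology, which vanishes for $q>n$.

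With $v_j=v_{dt_j}$, consider the $R$-linear operators
$$a_j=\pi^*dt_j\wedge,\qquad \iota_j=\iota_{v_j},\qquad c_j=c(dt_j)\wedge,\qquad K=\kappa\wedge .$$
Their bidegrees $(m,k)$ are $(1,1)$, $(-1,-1)$, $(1,0)$ and $(2,1)$. The operators $\dbar,a_j,\iota_j,c_j$ anticommute pairwise, since $v_j$ is holomorphic and vertical and $\kappa$ is closed of type $(1,1)$. The operator $K$ commutes with $\dbar,a_j,c_j$, and
\begin{equation}\label{comm}
[\iota_j,K]=c_j.
\end{equation}

Given a complex $(X,d)$ with anticommuting operators $\theta_j$, we write
$$X_\theta=\Big(X[\xi_1,\dots,\xi_n],\ d+\sum\xi_j\theta_j\Big).$$
The complexes $X_a$ and $X_c$ are graded by $m$, and $X_\iota$ is graded by $m-2k$.

\subsubsection*{Step 1: Hodge modules}
Let $\cK=A_a$, with its variables renamed $\eta_j$ and given weight $-1$. This is the associated graded of the filtered direct image of the $\mathcal D$-module of $N$. By strictness, $G_i=H^i(\cK)$ is the associated graded of the $\mathcal D$-module of $\sP_i(N)$. So $G_i$ is a finitely generated graded $R[\eta]$-module with support cycle $\CC(\sP_i(N))$. Moreover $K^i:G_{-i}\to G_i$ is an isomorphism. Deligne's criterion \cite{Del68} gives
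\begin{equation}\label{split}
\cK\cong\bigoplus_iG_i[-i]
\end{equation}
in the derived category of graded $R[\eta]$-modules.

Wedge product with $\Omega$ generates an action of $\mathfrak{sl}_2$ on $\bigoplus\Omega^p_M$. Its Weyl element $*:\Omega_M^{n+k}\to\Omega_M^{n-k}$ is a holomorphic bundle isomorphism that conjugates $a_j$ to $\iota_j$, up to a common sign. Such a sign can be absorbed by the weight grading, here and below. Hence
\begin{equation}\label{star}
A_\iota\cong\cK .
\end{equation}

\subsubsection*{Step 2: a linear model}
Let $\Lambda=\bigwedge(e_1,\dots,e_n)$, where $e_j$ has degree and weight $-1$. Form the Koszul complex $A'=\cK\otimes\Lambda$ with $de_j=\eta_j$. Setting $\eta$ and $e$ to zero gives a quasi-isomorphism $A'\to A$ commuting with $\iota_j$ and $c_j$. Filter $A'$ by
$$P_iA'=(\tau_{\le i}\cK)\otimes\Lambda,$$
where $\tau$ is the canonical truncation. The operators $\iota_j$ and $c_j$ are chain maps of $\cK$, so $\iota_jP_i\subset P_{i-1}$ and $c_jP_i\subset P_{i+1}$. We obtain a quasi-isomorphism
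$$\gr^PA'\longrightarrow\bar A:=\bigoplus_iG_i[-i]\otimes\Lambda$$
that commutes with the induced operators. Let $\bar A^{i,k}$ be the part of weight $k$ of the $i$-th summand. By \eqref{split}, $\bar A\cong A$ in the derived category of weight-graded $R$-modules.

Both quasi-isomorphisms survive twisting by $\iota$. Indeed the twisted differential preserves $k+\deg\xi$, and only finitely many $k$ occur in each degree $m-2k$, so the $\xi$-adic filtrations are finite. The second one also survives twisting by $c$, which preserves $i-\deg\xi$.

The operator $c$ preserves $k$, and $\iota$ preserves $j=i-k$. So we have decompositions
$$\bar A_c=\bigoplus_k\bar A_c^{\,k},\qquad \bar A_\iota=\bigoplus_j\bar A_\iota^{\,j}.$$
On $\bar A_c^{\,k}$ we use the index $q=m+n-k$ as well as $m$. Since $\bar A\cong A$, the cohomology of $\bar A_c^{\,k}$ vanishes for $q>n$, and vanishes entirely for $|k|>n$.

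By hard Lefschetz, $K$ is the raising operator of an $R[\eta]$-linear action of $\mathfrak{sl}_2$ on $\bigoplus G_i$, with $G_i$ of $\mathfrak{sl}_2$-weight $i$. The operator $\iota_j$ has $\mathfrak{sl}_2$-weight $-1$, and by \eqref{comm} it is killed by $(\operatorname{ad}K)^2$. Therefore $\iota_j$ and $c_j$ span a copy of the standard representation, or are both zero. The Weyl element conjugates $\iota_j$ to $c_j$ up to a common sign, and acts on the gradings of $\bar A$ by
$$(i,m,k)\longmapsto(-i,\ m-2i,\ k-i).$$
It yields isomorphisms
\begin{equation}\label{weyl}
\bar A_\iota^{\,j}\cong\bar A_c^{\,-j},
\end{equation}
under which the degree $j+q-n$ on the left corresponds to the index $q$ on the right. In particular $\bar A_\iota^{\,j}$ has no cohomology in degrees above $j$.

\subsubsection*{Step 3: cohomology of the linear model}
We claim that $\bar A_\iota^{\,j}\cong G_j[-j]$. Filter $A'_\iota$ by the subcomplexes
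$$F_j=\bigoplus_k(P_{j+k}A')^{\text{weight }k}[\xi].$$
This filtration is exhaustive and bounded below, and $\gr^F_j\simeq\bar A_\iota^{\,j}$. Thus $F_j$ has no cohomology above degree $j$. The map $F_j\to A'_\iota\simeq A_\iota$ therefore factors through a map
$$f_j:F_j\to\tau_{\le j}A_\iota .$$

For a complex $X$ of $R[\xi]$-modules, let $\beta(X)$ be the total dimension of the cohomology of $X\otimes^L\C$, where $\C$ is the residue field at the origin. Let $\beta_{i,k}$ be the total dimension of the cohomology of $\bar A^{i,k}\otimes_R^L\C$. Then
$$\beta(\gr^F_j)=\sum_{i-k=j}\beta_{i,k},\qquad \beta(G_i)=\sum_k\beta_{i,k}.$$
By \eqref{split} and \eqref{star}, $\beta(A_\iota)=\sum_i\beta(G_i)=\sum_j\beta(\gr_j^F)$. So $F_j\otimes^L\C\to A_\iota\otimes^L\C$ is injective on cohomology, and the same is true of $f_j\otimes^L\C$. This gives
\begin{equation}\label{ineq}
\sum_{l\le j}\beta(\gr^F_l)\le\sum_{l\le j}\beta(G_l)\qquad\text{for all } j,
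\end{equation}
with equality for large $j$.

Now $\sum_k\beta_{i,k}$ is an even function of $i$ by hard Lefschetz. Also $\sum_i\beta_{i,k}$ is an even function of $k$, by $\bar A\cong A$ and the isomorphism $*$. Hence
$$\sum_jj\,\beta(\gr^F_j)=\sum_{i,k}(i-k)\beta_{i,k}=0=\sum_jj\,\beta(G_j).$$
This forces equality in \eqref{ineq} for every $j$. So $f_j\otimes^L\C$ is a quasi-isomorphism, and by the graded Nakayama lemma so is $f_j$. The claim follows.

By \eqref{weyl}, the cohomology of $\bar A_c^{\,k}$ is $G_{-k}$, placed at $q=n$.

\subsubsection*{Step 4: the formal neighborhood}
Let $p=n+k$. The $\xi$-adic completion of the stalk of $\cE^p(N)$ at $(b_0,0)$ is $\big(A^{p,\bullet}[[\xi]],\ \dbar+\sum\xi_jc_j\big)$. We may replace $A^{p,\bullet}$ by the part of weight $k$ of $A'$. Filter the resulting complex by requiring, for the $l$-th step, that the coefficients of the monomials of degree $r$ lie in $P_{r-l}A'$. This is a complete filtration by subcomplexes, and its associated graded is quasi-isomorphic to $\bar A_c^{\,k}$.

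By Step 3, the stalk of $\cE^p(N)$ is therefore a single module $E^p$ in degree $n$. Its completion has a $\xi$-good filtration with associated graded $G_{n-p}$. In particular $\dim E^p\le n$. Since $E^p$ has projective dimension at most $n$ over a regular local ring of dimension $2n$, it is Cohen--Macaulay of dimension $n$, or zero. So it has no nonzero submodule of smaller dimension.

\subsubsection*{Step 5: the isomorphism}
Place $\Omega^p_M\otimes\cP_N$ in degree $-p$, with differential $\iota_{v_\xi}$, and take the direct image under $\pr$. It is computed by forms depending holomorphically on $\xi$. By \eqref{comm}, their differential is
$$\dbar+\sum\xi_jc_j+\sum\xi_j\iota_j=e^{-K}\Big(\dbar+\sum\xi_j\iota_j\Big)e^{K}.$$
By \eqref{star}, the cohomology in degree $n-p$ is the analytic sheaf defined by $G_{n-p}$. By Step 4, its stalk at $(b_0,0)$ is also the cohomology at $E^p$ of the complex
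\begin{equation}\label{row}
\cdots\to E^{p+1}\to E^p\to E^{p-1}\to\cdots .
\end{equation}

For a finitely generated $R[[\xi]]$-module $X$ of dimension at most $n$, let $\mu(X)$ be the $n$-dimensional multiplicity at the origin of its associated graded for a $\xi$-good filtration. This number does not depend on the filtration. It is additive, and it is positive when $\dim X=n$. By Step 4, $E^p$ has the same $\mu$ as its subquotient $G_{n-p}$. So the images of the maps in \eqref{row} have dimension less than $n$, and Step 4 shows that they vanish.

Thus $\cE^p(N)$ is identified with $G_{n-p}[-n]$ near $(b_0,0)$. The identification uses only $\Omega$ and $\kappa$, so it holds along the whole zero section. Finally, $\sP_{n-p}(N)\cong\sP_{p-n}(N)$ gives the last assertion. \qed

\subsection{T-duality for the polarization}\label{dual}
We now glue the local pictures, using $L$ as the underlying smooth line bundle.

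\begin{prop}\label{torsor}
There are a holomorphic affine bundle $\cT\to B$ modeled on $T^*B$, and a holomorphic line bundle $\cP$ on $\cT\times_BM$, with the following properties.
\begin{enumerate}
\item The class $c_1(\cP)$ is the pull-back of $c_1(L)$.
\item Every flat unitary connection $N$ on $L|_{M_U}$ defines a holomorphic section $\sigma_N$ of $\cT$ over $U$. This section depends affinely on $N$, and $\sigma_{N(u)}(b)=\sigma_N(b)+\xi(u)$.
\item Under $\xi\mapsto\sigma_N+\xi$, the bundle $\cP$ is isomorphic to $\cP_N$ locally over $U$.
\end{enumerate}
\end{prop}

\begin{proof}
Cover $B$ by finitely many small balls $U_i$, with flat unitary connections $N_i$ on $L|_{M_{U_i}}$. By \eqref{matsushita} we can write
$$(N_j-N_i)^{0,1}=c(\xi_{ij})+\dbar f_{ij}$$
with a unique holomorphic $1$-form $\xi_{ij}$ on $U_i\cap U_j$. The $\xi_{ij}$ form a cocycle, which defines $\cT$.

The coboundary of $(f_{ij})$ is holomorphic, so it is pulled back from $B$. As $H^2(B,\cO_B)=0$, we may arrange that it is zero. The functions $e^{f_{ij}}$ then glue the bundles $\cP_{N_i}$ to a bundle $\cP$. It is smoothly isomorphic to the pull-back of $L$, because $(f_{ij})$ is a smooth coboundary. For any other $N$, define $\sigma_N$ by decomposing $(N-N_i)^{0,1}$ in the same way.
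\end{proof}

We call the points $\sigma_N(b)$ \emph{unitary}. Put $\cE^p=R\pr_*(\Omega^p_M\otimes\cP)$, a complex on $\cT$, and let $\Sigma\subset\cT$ be the union of the supports of the $\cE^p$. By Theorem \ref{transform}, the unitary points have an open neighborhood $\cT^\circ$ on which $\cE^p=E^p[-n]$, for a coherent sheaf $E^p$ with support of dimension $n$. The same theorem gives
\begin{equation}\label{support}
\sigma_N(b)\in\Sigma\iff b\text{ lies in the closed support of }R\pi_*N .
\end{equation}

Although $L$ is not holomorphic on $M$, we may define
$$\chi(M,\Omega^p\otimes L)=\int_M\ch(\Omega^p_M)\,e^{c_1(L)}\td(M).$$

\begin{lemma}\label{grr}
For every continuous section $\sigma:B\to\cT^\circ$,
$$\chi(M,\Omega^p\otimes L)=(-1)^n\,\sigma\cdot[E^p],$$
where the right side is the intersection number with the support cycle.
\end{lemma}

\begin{proof}
The relative tangent class of $\pr$ is the pull-back of $T_M-\pi^*T_B$. Riemann--Roch for proper holomorphic maps \cite{Lev} gives
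$$\ch(\cE^p)\td(B)=\pr_*\big(\ch(\Omega^p_M)e^{c_1(L)}\td(M)\big)$$
in $H^*(\cT,\Q)=H^*(B,\Q)$. Pull back by $\sigma$ and integrate. On $\cT^\circ$, the class $\ch(E^p)$ is the dual of $[E^p]$ plus terms of degree above $2n$, and these vanish on $B$.
\end{proof}

\section{The twisted genus is the Bohr--Sommerfeld count}\label{mainsec}

\begin{theorem}\label{main}
Let $\pi:M\to\PP^n$ be as in Section \ref{facts}, with $[\Re\Omega]$ integral. Then $H^*(F_b,L)=0$ for all but finitely many $b$, and for every $p$
$$\chi(M,\Omega^p\otimes L)=\sum_{b\in\PP^n}\sum_q(-1)^qh_b^{p,q}.$$
\end{theorem}

The T-dual of $L$ is the section $b\mapsto\sigma_{L_b}(b)$ of $\cT$. It need not be continuous across the discriminant, so we shall apply Lemma \ref{grr} to approximations of it. To control them we study the action variables in Section \ref{positive}. The theorem is proved in Section \ref{proof}.

\subsection{Positivity of the action variables}\label{positive}
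Fix $b_0$, $U$ and $Z$ as in Section \ref{action}. Let $b$ lie in a stratum $W$. On $H^1(Y_b)$ we have the form
$$Q(u,u')=\int_{Y_b}u\wedge u'\wedge\kappa^{n-1}\Big/\int_{Y_b}\kappa^n .$$
The pull-back of $\kappa$ is semipositive, is positive on a dense open set, and has a rational class. So $Q$ polarizes this variation of Hodge structure. Let $\langle\cdot,\cdot\rangle$ be the Hodge metric and $|\cdot|_H$ its norm. We pull classes back from $F_b$ to $Y_b$ without changing notation.

For $v\in T_bW$, the derivative $\partial_vZ\in H^1(Y_b,\C)$ is the class of the holomorphic $1$-form $\varphi_v=\iota_{\tilde v}\Omega|_{Y_b}$. Here $\tilde v$ is any lift of $v$.

\begin{lemma}\label{pairing}
There are constants $C_n\in\C^\times$ and $C>0$ such that, for $v\in T_bW$ and $u\in H^1(F_b,\R)$,
$$\xi(u)(v)=C_n\,Q(u,\partial_vZ),\qquad |v|\le C\,|\partial_vZ|_H .$$
\end{lemma}

\begin{proof}
Let $\xi$ be any holomorphic $1$-form near $b$. The field $v_\xi$ is tangent to the components of $F_b$, so it lifts to a dense open subset of $Y_b$. There $\varphi_v(v_\xi)=\Omega(\tilde v,v_\xi)=-\xi(v)$. Contracting the identity $\varphi_v\wedge\kappa^n=0$ with $v_\xi$ gives
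$$-\xi(v)\,\kappa^n=n\,\varphi_v\wedge c(\xi)\wedge\kappa^{n-1}.$$
Integrate over $Y_b$. If $[c(\xi)]=[-2\pi i\,u^{0,1}]$ we get the first formula. For the second, apply the Cauchy--Schwarz inequality, and note that the pointwise $\kappa$-norm of $c(\xi)$ on $F_b$ is $O(|\xi(b)|)$.
\end{proof}

We identify a complex covector $\zeta$ with the real covector $\Im(\zeta/C_n)$. This respects the conormal spaces of complex submanifolds. Put $\rho(b)=|b|$.

\begin{prop}\label{radial}
Let $r=|b|>0$ be sufficiently small, and let $b\in W$. Suppose that $u\in H^1(F_b,\R)$ satisfies $\|u-\Re Z(b)\|\le r^3$. Then $\xi(u)|_{T_bW}$ is not a non-positive multiple of $d\rho|_{T_bW}$. In particular it is not zero.
\end{prop}

\begin{proof}
Suppose not. By Lemmas \ref{holder} and \ref{pairing}, the offending pairs $(b,u)$ form a definable set. So there is a definable $C^1$ arc $(b(r),u(r))$ of such pairs, lying over one cell, with $|b(r)|=r$. All statements below are for $r\to0^+$.

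Identify the groups $H^1(Y_{b(r)},\R)$ with one vector space $V$, and write $Z(b(r))=y(r)+ix(r)$ with $x,y\in V$. Since $d\rho(b')=1$, our assumption gives
\begin{equation}\label{bad}
Q(u,x')\le0 .
\end{equation}
The class $y'+ix'$ is holomorphic, so $Q(w,x')=\langle w,y'\rangle$ for all $w\in V$. Since $|b'|\ge1$, Lemma \ref{pairing} bounds $|y'|_H$ away from zero.

\emph{An asymptotically orthogonal basis.}
In a normal crossings compactification of $W$, the arc eventually lies in a sector with bounded arguments. By \cite[Theorems 1.3 and 1.5, and \S4.5]{BKT}, the Hodge metric along the arc is definable and stays in finitely many Siegel sets of $\mathrm{GL}(V)$. Hence it eventually stays in one.

Thus $V$ has a fixed basis $(e_j)$ whose Gram--Schmidt orthogonalization $f_j=e_j-\sum_{i<j}\nu_{ij}(r)e_i$ has bounded coefficients $\nu_{ij}$, and satisfies $|e_i|_H=O(|f_j|_H)$ for $i\le j$. The $\nu_{ij}$ are definable, so they converge. Replace $e_j$ by $e_j-\sum_{i<j}\nu_{ij}(0)e_i$, which differs from $f_j$ by $o(|f_j|_H)$. The new basis is constant, and
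$$\langle e_i,e_j\rangle=o\big(|e_i|_H|e_j|_H\big)\qquad(i\ne j).$$
Put $g_i=|e_i|_H^2$ and $y=\sum y_ie_i$.

\emph{Growth of the components.}
Let $f$ be a nonzero definable germ with $f=O(r^\delta)$. Then $rf'/f$ has a limit in $[\delta,\infty]$, and $f'=O(1/r)$. If the limit is infinite, then $f$ and $f'$ are $O(r^l)$ for every $l$. By Lemma \ref{holder} this applies to the components of $x$ and $y$. So
$$y_iy_i'\ge0,\qquad |y|_H=O(r|y'|_H),\qquad x'=O(1/r)\ \text{ in a fixed norm}.$$

Choose $k$ such that $g_ky_k'^{\,2}$ is eventually maximal. It is then comparable to $|y'|_H^2$, and asymptotic orthogonality gives
$$(1+o(1))\,g_ky_k'=\langle e_k,y'\rangle=Q(e_k,x')=O(1/r).$$
If $ry_k'/y_k$ tended to infinity, then $g_ky_k'^{\,2}=O(|y_k'|/r)$ would tend to zero. This contradicts the lower bound on $|y'|_H$. So $ry_k'/y_k$ is bounded, and for some $\epsilon_1,\epsilon_2>0$
$$Q(y,x')=\langle y,y'\rangle=\sum_ig_iy_iy_i'+o\big(r|y'|_H^2\big)\ge\epsilon_1r|y'|_H^2\ge\epsilon_2r .$$
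Finally $Q(u-y,x')=O(r^2)$. Hence $Q(u,x')>0$, which contradicts \eqref{bad}.
\end{proof}

A small value of $\|u\|$ does not make the covector $\xi(u)$ uniformly small. The next lemma shows that Theorem \ref{transform} nevertheless applies uniformly at unitary points. Write $\sigma_0=\sigma_{L_{b_0}}$.

\begin{lemma}\label{cone}
After shrinking $U$, there is $\epsilon_0>0$ with the following property. If $b\in U$, $\|u\|\le\epsilon_0$ and $\sigma_0(b)+\xi(u)\in\Sigma$, then $\sigma_0(b)\in\Sigma$ and $\xi(u)\in T^*_\cW B$.
\end{lemma}

\begin{proof}
Let $\Sigma_b=\{u\in H^1(F_b,\R):\sigma_0(b)+\xi(u)\in\Sigma\}$. By \eqref{support}, $u\in\Sigma_b$ exactly when $b$ lies in the support of the $\cW$-constructible complex $R\pi_*L_{b_0}(u)$. So $\Sigma_b$ is locally constant along each stratum.

The cells meet $U$ in finitely many connected pieces. Hence only finitely many sets $\Sigma_b$ occur, once they are written in the chosen bases. By Theorem \ref{transform}, each of them is near $0$ either empty or a cone. So there is $\epsilon_0>0$ such that $u\in\Sigma_b$ and $\|u\|\le\epsilon_0$ imply $su\in\Sigma_b$ for all $s\in[0,1]$.

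Taking $s=0$ gives the first assertion. For small $s>0$, Theorem \ref{transform} puts $s\xi(u)$ in the singular support of $R\pi_*L_{b_0}$, which gives the second.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proof}

\subsubsection{Finiteness}
Call $b$ \emph{special} if $\sigma_{L_b}(b)\in\Sigma$. By \eqref{support}, $H^*(F_b,L)=0$ unless $b$ is special. For $b$ near any point $b_0$, equation \eqref{shift} gives
$$\sigma_{L_b}(b)=\sigma_0(b)+\xi(\Re Z(b)).$$
If $b\ne b_0$ is special and close to $b_0$, then Lemmas \ref{holder} and \ref{cone} give $\xi(\Re Z(b))\in T^*_\cW B$. This contradicts Proposition \ref{radial}. So the special points have no accumulation point, and there are finitely many.

\subsubsection{Approximation}
Let $\epsilon>0$. By Lemma \ref{holder}, we can cover $B$ by small balls $U_i$, centered at points $b_i$, on which the action variable based at $b_i$ has norm at most $\epsilon$. For a subordinate partition of unity $(\psi_i)$, put
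$$\sigma^\epsilon=\sum_i\psi_i\,\sigma_{L_{b_i}} .$$
This is a smooth section of $\cT$. Its values are unitary, because a constant convex combination of flat unitary connections is flat and unitary. Near any $b_0$, equation \eqref{shift} shows that
\begin{equation}\label{approx}
\sigma^\epsilon(b)=\sigma_0(b)+\xi(u_b),\qquad\|u_b-\Re Z(b)\|\le\epsilon .
\end{equation}

Choose disjoint closed balls of a small radius $r$ around the special points. If $b_0$ is not special, then $\sigma_0$ avoids $\Sigma$ near $b_0$. By \eqref{approx} and Lemmas \ref{holder} and \ref{cone}, so does $\sigma^\epsilon$ on a fixed neighborhood of $b_0$, for all small $\epsilon$. By compactness we can fix $\epsilon\le r^3$ such that $\sigma^\epsilon$ meets $\Sigma$ only inside the chosen balls. The number $\sigma^\epsilon\cdot[E^p]$ is then a sum of local terms.

\subsubsection{The local terms}
Let $D$ be the ball around a special point $b_0$. Put $\zeta(b)=\xi(u_b)$, a smooth covector field on $D$. We may suppose that $r$ was chosen so that $\|u_b\|\le\epsilon_0$ on $D$, and so that $\partial D$ is transverse to the strata.

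First deform $\sigma^\epsilon$ through the unitary sections $\sigma_0+s\zeta$, for $0<s\le1$. By Lemma \ref{cone} and Proposition \ref{radial}, they avoid $\Sigma$ over $\partial D$. For small $s$ the section lies in the neighborhood of $\sigma_0(D)$ where Theorem \ref{transform} identifies $[E^p]$ with the conic cycle $\CC(\sP)$, for $\sP=\sP_{p-n}(L_{b_0})$.

Next deform $\zeta$ linearly to $d(\rho^2)$. By Proposition \ref{radial}, this homotopy avoids $T^*_\cW B$ over $\partial D$. The local term is therefore the intersection number of $\CC(\sP)$ with the graph of $d(\rho^2)$.

Kashiwara's index theorem \cite{Kas}, \cite[\S9.5]{KS} identifies this number with the Euler characteristic of the stalk $\sP_{b_0}$. Here the characteristic cycle of a perverse sheaf is effective, and the graph is oriented by $B$; for $\sP=\C[n]$ both numbers equal $(-1)^n$. The local term is thus
$$\sum_q(-1)^{q-n}h^{p,q}_{b_0}.$$
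Summing over the special points and applying Lemma \ref{grr} proves the theorem. \qed

\subsection{Hyper-K\"ahler twist}\label{twist}
Choose a K\"ahler class on $M$ with the same Beauville--Bogomolov square as $[\Re\Omega]$. Its Ricci-flat metric has a parallel complex structure $J$ with K\"ahler form $\Re\Omega$. On $M_J$ the bundle $L$ is holomorphic and ample, and the fibers of $\pi$ are special Lagrangian. The manifolds $M$ and $M_J$ have the same Chern classes, so
$$\chi(M,\Omega^p\otimes L)=\chi(M_J,\Omega^p_{M_J}\otimes L).$$
Theorem \ref{intro} follows.

It is convenient to collect the contributions of a fiber in its \emph{weight}
$$w_b(y)=\sum_{p,q}(-1)^{p+q}\,h^{p,q}_b\,y^{p-n}.$$
By hard Lefschetz it is a polynomial in $z=y-2+y^{-1}$. Its value at $y=1$ is the Euler number $e(F_b)$. A smooth Bohr--Sommerfeld fiber has weight $z^n$.

Replacing $\Omega$ by $l\Omega$ replaces $L$ by $L^l$. Combining Theorem \ref{main} with the equality $h^{p,q}(M)=\dim\gr^P_pH^{p+q}(M)$ of \cite{SY}, we obtain an analogue of Ehrhart's theorem.

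\begin{corollary}
The sum of the weights of the fibers for $L^l$ is a polynomial in $l\ge1$. If $M$ is projective, its value at $l=0$ is
$$\sum_{p,q}(-1)^{p+q}\dim\gr^P_pH^{p+q}(M,\C)\;y^{p-n}.$$
\end{corollary}

\begin{corollary}\label{product}
Let $M$ be of $K3^{[n]}$ type, and let $c_1(L)$ have Beauville--Bogomolov square $2d$. Then $\sum_bw_b(y)$ is the coefficient of $t^n$ in
$$\prod_{k\ge1}\frac1{(1-t^k)^{24}}\left(1-\frac{z\,t^k}{(1-t^k)^2}\right)^{-(dk^2+2)} .$$
\end{corollary}

\begin{proof}
By Theorem \ref{main}, the sum is $y^{-n}\sum_p(-y)^p\chi(M,\Omega^p\otimes L)$. This is a polynomial in $d$ that depends only on the deformation type of $M$ \cite[\S2.3]{Got}. G\"ottsche's formula for Hilbert schemes \cite[Corollary 1.2]{Got} gives the generating series
$$\prod_{k\ge1}\frac{(1-t^k)^{2dk^2-20}}{\big((1-yt^k)(1-y^{-1}t^k)\big)^{dk^2+2}} .$$
It remains to substitute $(1-yt^k)(1-y^{-1}t^k)=(1-t^k)^2-zt^k$.
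\end{proof}

For example, let $S$ be a projective K3 surface with $\operatorname{Pic}S=\Z\beta_0$, where $\beta_0$ is ample. Suppose that $[\Re\Omega_S]$ is integral of square $2d$. Let $\beta=m\beta_0$, and let $\chi$ be prime to $m$. The moduli space of stable sheaves with Mukai vector $(0,\beta,\chi)$ is of $K3^{[g]}$ type, where $\beta^2=2g-2$, and it fibers over $|\beta|=\PP^g$. By the Mukai isometry \cite{Yos}, the real part of its symplectic form is again integral of square $2d$.

When $m>1$, the linear system contains reducible and non-reduced curves. Corollary \ref{product} shows that the total weight of the curves in $|\beta|$ nevertheless depends only on $g$ and $d$, and not on $m$ or $\chi$.

Finally, we recover the classical case $n=1$. An elliptic K3 surface has no multiple fibers, so $\sP_{\pm1}(L_b)$ is $\C[1]$ if $L$ is trivial on $F_b$, and zero otherwise. The weight is accordingly $z+e(F_b)$ or $e(F_b)$. Corollary \ref{product} reads $\sum_bw_b=(d+2)z+24$. It combines Tyurin's count of $d+2$ Bohr--Sommerfeld fibers with the count of $24$ singular fibers.

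\begin{thebibliography}{99}

\bibitem{And} J.~E. Andersen, \emph{Geometric quantization of symplectic manifolds with respect to reducible non-negative polarizations}, Comm. Math. Phys. \textbf{183} (1997).

\bibitem{Ari} D. Arinkin, \emph{Cohomology of line bundles on compactified Jacobians}, Math. Res. Lett. \textbf{18} (2011).

\bibitem{BKT} B. Bakker, B. Klingler and J. Tsimerman, \emph{Tame topology of arithmetic quotients and algebraicity of Hodge loci}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem{CL} J.~B. Carrell and D.~I. Lieberman, \emph{Holomorphic vector fields and Kaehler manifolds}, Invent. Math. \textbf{21} (1973).

\bibitem{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. \textbf{44} (2000).

\bibitem{Del68} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES \textbf{35} (1968).

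\bibitem{Del74} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974).

\bibitem{vdDM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996).

\bibitem{Fuj} A. Fujiki, \emph{Duality of mixed Hodge structures of algebraic varieties}, Publ. RIMS \textbf{16} (1980).

\bibitem{FFY} H. Fujita, M. Furuta and T. Yoshida, \emph{Torus fibrations and localization of index I}, J. Math. Sci. Univ. Tokyo \textbf{17} (2010).

\bibitem{Got} L. G\"ottsche, \emph{Refined Verlinde formulas for Hilbert schemes of points and moduli spaces of sheaves on K3 surfaces}, \'Epijournal G\'eom. Alg\'ebrique \textbf{4} (2020), Art. 15.

\bibitem{Hat} K. Hattori, \emph{Spectral convergence in geometric quantization on K3 surfaces}, arXiv:2011.11833.

\bibitem{Kas} M. Kashiwara, \emph{Index theorem for constructible sheaves}, Ast\'erisque \textbf{130} (1985).

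\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{LLW} S.-C. Lau, N.~C. Leung and B. Wu, \emph{Mirror maps equal SYZ maps for toric Calabi--Yau surfaces}, Bull. Lond. Math. Soc. \textbf{44} (2012); arXiv:1008.4753.

\bibitem{Lev} R.~N. Levy, \emph{The Riemann--Roch theorem for complex spaces}, Acta Math. \textbf{158} (1987).

\bibitem{Mat00} D. Matsushita, \emph{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. \textbf{7} (2000).

\bibitem{Mat05} D. Matsushita, \emph{Higher direct images of dualizing sheaves of Lagrangian fibrations}, Amer. J. Math. \textbf{127} (2005).

\bibitem{MSY} D. Maulik, J. Shen and Q. Yin, \emph{Fourier--Mukai transforms and the decomposition theorem for integrable systems}, arXiv:2301.05825.

\bibitem{PPS} G. Pareschi, M. Popa and C. Schnell, \emph{Hodge modules on complex tori and generic vanishing for compact K\"ahler manifolds}, Geom. Topol. \textbf{21} (2017).

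\bibitem{Sai} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS \textbf{24} (1988).

\bibitem{Sch} C. Schnell, \emph{Hodge theory and Lagrangian fibrations on holomorphic symplectic manifolds}, arXiv:2303.05364.

\bibitem{SY} J. Shen and Q. Yin, \emph{Topology of Lagrangian fibrations and Hodge theory of hyper-K\"ahler manifolds}, Duke Math. J. \textbf{171} (2022).

\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is T-duality}, Nuclear Phys. B \textbf{479} (1996).

\bibitem{Tyu} A. Tyurin, \emph{Geometric quantization and mirror symmetry}, arXiv:math/9902027.

\bibitem{Yos} K. Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. \textbf{321} (2001).

\end{thebibliography}

\end{document}
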